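\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\bX}{\mathbf X}
\newcommand{\bm}{\mathbf m}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\num}{num}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

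\title{On Product Sets of Sets with Few Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to $o(1)$ in the exponent of the logarithm, the smallest
possible $h$-fold product set of a set of integers with polylogarithmic
doubling. If $\A\subset\Z$ and $|\A+\A|\ll|\A|(\log|\A|)^{\kappa}$, then
\[
|\A^h|\ge \frac{|\A|^h}{(\log|\A|)^{\lambda h\log h-h+1+o(1)}},
\qquad\text{where }\lambda\ge1,\quad \lambda\log\lambda-\lambda+1=\kappa .
\]
This is sharp for every $h\ge2$ and every $\kappa\ge0$. The case $\kappa=0$
is a conjecture of Xu and Zhou, which for $h=2$ is due to Elekes and Ruzsa.

We also prove the conjectured bound for all finite sets of integers with a
loss polynomial in the doubling constant $K$. For
$K\le\exp((\log|\A|)^{1/30})$, we show that the exponent of $K$ can be made
arbitrarily small at the cost of a power of $\log|\A|$, and we prove an
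inverse theorem.
\end{abstract}
\maketitle

\section{Introduction}

Erd\H{o}s \cite{Erd60} showed that the number of distinct entries in the
$N\times N$ multiplication table is smaller than $N^2$ by a power of
$\log N$, and Ford \cite{Ford} found its order of magnitude. The cause is
arithmetic. Most integers up to $N$ have about $\log\log N$ prime factors, so
most products have abnormally many. Write
\[
\A+\A=\{a+a':a,a'\in\A\},\qquad \A^h=\{a_1\cdots a_h:a_i\in\A\}.
\]
The integers up to $N$ with about $\log\log N$ prime factors form a set with
$|\A+\A|\ll|\A|$ and $|\A^h|\le|\A|^h(\log|\A|)^{-(h\log h-h+1)+o(1)}$.

The sum-product conjecture \cite{ES} predicts that every set of integers with
few sums has almost as many products as possible. A sharp form of this
prediction says that no set with bounded doubling beats the example above.

\begin{conjecture}[Elekes and Ruzsa \cite{ER} for $h=2$; Xu and Zhou
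{\cite[Conjecture 7.3]{XZ}}]\label{conj}
Let $h\ge2$ and let $\A\subset\Z$ be finite with $|\A+\A|\ll|\A|$. Then
\[
|\A^h|\ge|\A|^h(\log|\A|)^{-(h\log h-h+1)-o(1)}.
\]
\end{conjecture}

For $h=2$, following work of Nathanson and Tenenbaum \cite{NT}, Elekes and
Ruzsa \cite{ER} obtained the exponent $1$ in place of $2\log2-1$. Solymosi
\cite{Sol} proved that
\begin{equation}\label{eq:sol}
|\A+\A|\le K|\A|\implies|\A^2|\gg\frac{|\A|^2}{K^2\log|\A|}.
\end{equation}
The exponent $2\log 2-1$ was obtained by Pomerance and S\'ark\"ozy \cite{PS}
for dense subsets of $\{1,\dots,N\}$, and by Xu and Zhou \cite{XZ} for dense
subsets of any arithmetic progression. The geometric arguments of
\cite{ER,Sol} are specific to two factors. For general $h$ and bounded
doubling, Chang \cite{ChangGAP} proved that $|\A^h|\ge|\A|^{h-o(1)}$.

Our first result proves Conjecture~\ref{conj} for every $h$, in a form that
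applies to all sets of integers.

\begin{theorem}\label{thm:all}
For every $h\ge2$ and $\ee>0$ there is $C>0$ such that every finite
$\A\subset\Z$ with $|\A|\ge2$ and $|\A+\A|\le K|\A|$ satisfies
\[
|\A^h|\gg_{h,\ee}\frac{|\A|^h}{K^{C}(\log|\A|)^{h\log h-h+1+\ee}}.
\]
\end{theorem}

When $K$ is a power of $\log|\A|$, the dependence on $K$ affects the exponent
of the logarithm. Our main result finds this exponent in every case.

\begin{theorem}\label{thm:profile}
Fix $h\ge2$ and $\kappa\ge0$, and define $\lambda\ge1$ by
$\lambda\log\lambda-\lambda+1=\kappa$. Then, as $N\to\infty$,
\[
\min\big\{|\A^h|:\A\subset\Z,\ |\A|=N,\ |\A+\A|\le4N(\log N)^\kappa\big\}
=\frac{N^h}{(\log N)^{\lambda h\log h-h+1+o(1)}}.
\]
\end{theorem}

The exponent is attained by integers with about $\lambda\log\log N$ prime
factors. The lower bound comes from a family of inequalities that holds for
much larger $K$.

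\begin{theorem}\label{thm:family}
Fix $h\ge2$ and $\sigma>0$, and put
$\beta(\sigma)=h(h^\sigma-1)/\sigma-h+1$. If $\A\subset\Z$ is finite and
$|\A+\A|\le K|\A|$ with $K\le\exp((\log|\A|)^{1/30})$, then
\[
|\A^h|\ge\frac{|\A|^h}{K^{h/\sigma+o(1)}(\log|\A|)^{\beta(\sigma)+o(1)}}.
\]
\end{theorem}

\begin{remark}
For $h=2$, the choice $\sigma=1$ gives the exponents in \eqref{eq:sol}, and
$\sigma=2$ gives the denominator $K(\log|\A|)^2$. By
Theorem~\ref{thm:profile}, the inequality \eqref{eq:sol} gives the right
exponent for exactly one value of $\kappa$, namely $2\log2-1$. Taking
$\sigma$ large makes the exponent of $K$ as small as we please.
\end{remark}

In the same range, a noticeable saving occurs only for dilates of sets of
rationals of polynomial height.

\begin{theorem}\label{thm:inverse}
Fix $h\ge2$ and $\ee>0$. Let $\A$ and $K$ be as in Theorem~\ref{thm:family},
with $|\A|$ sufficiently large, and suppose that
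$|\A^h|\le|\A|^h(K\log|\A|)^{-\ee}$. Then there is a positive integer $g$
such that, for all but $\ee|\A|$ elements $a\in\A$, the reduced numerator and
denominator of $|a|/g$ are at most $|\A|^{16h}$.
\end{theorem}

The multiplicative energy is dominated by atypical products, so we work with
the following quantity instead.

\begin{definition}[Multiplicative defect]
Let $\A$ be a finite set of nonzero rationals, and let
$\bX=(X_1,\dots,X_h)$ have independent coordinates, each uniform on $\A$.
The \emph{multiplicative defect} of $\A$ is the conditional entropy
\[
\Delta_h(\A):=\HH(\bX\mid\Pi),\qquad\text{where }\Pi=X_1\cdots X_h .
\]
\end{definition}

In the two main estimates, $\A$ is a set of $N$ nonzero integers with
$|\A+\A|\le KN$, the size $N$ is sufficiently large, and
\[
\ell:=\log K+\log\log N,\qquad
\ell^*:=\frac{\ell\log\log\ell}{\log\ell}=o(\ell).
\]

\begin{theorem}\label{thm:crude}
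We have $\Delta_h(\A)\ll\ell$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Fix $\sigma>0$. If $\ell\le(\log N)^{1/25}$, then there is $\A'\subseteq\A$
with $|\A'|\ge N/4$ and
\begin{equation}\label{eq:sharp}
\Delta_h(\A')\le\frac h\sigma\log K+\beta(\sigma)\log\log N+O(\ell^*).
\end{equation}
\end{theorem}

\subsection{Proof ideas}
Two factorizations of a product differ by moving primes between the factors.
To prove Theorem~\ref{thm:crude}, we reveal the factorization of a random
element of $\A$ one prime at a time. We show that the next exponent can be
guessed with only $O(\ell)$ errors in total, however large the elements of
$\A$ are. A single error among the $h$ factors is visible in the product, and
simultaneous errors are rare. The use of prime valuations in sum-product
problems goes back to \cite{ChangES,BC}, and decision trees appear in
\cite{PZ}. Zhang, Zeng and Wang \cite[Section 2]{ZZW} use predictors, and the
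same distinction between single and double errors, to bound sumsets from
below. We control the number of errors with the entropy inequalities of
Green, Manners and Tao \cite{GMT}.

In Theorem~\ref{thm:sharp} we cannot afford an additional fixed power of $K$,
so we cannot pass to a structured subset by Freiman's theorem. Instead we use
a progression inside $2\A-2\A$ to test divisibility in $\A$. It shows that
two factorizations whose ratios have small height differ at only $o(\ell)$
primes. The predictor then shows that they account for only $o(\ell)$
entropy.

As in \cite{XZ}, we next reduce to an essential case in which the elements are
not too large. For this we use a higher moment form of Gallagher's larger
sieve \cite{Gal}. In the essential case, the uniform measure on a large subset
$\A'$ is at most $3K$ times the law of $S-U$, where $S$ and $U$ are uniform on
$\A'+\A'$ and $\A'$. The medium-sized prime factors of $S-U$ are almost
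independent. What remains is a moment estimate for localized factorizations,
which we prove by the Fourier method used for Hooley's functions in
\cite{HT}.

\subsection{Organization}
Section~\ref{sec:reduction} deduces
Theorems~\ref{thm:all}--\ref{thm:family} from the two entropy estimates.
Section~\ref{sec:predict} proves Theorem~\ref{thm:crude}.
Section~\ref{sec:div} treats divisibility and ratios of small height. In
Section~\ref{sec:large} we prove Theorem~\ref{thm:inverse} and reduce
Theorem~\ref{thm:sharp} to its essential case. That case is proved in
Section~\ref{sec:essential}, using the moment estimate of
Section~\ref{sec:model}. Section~\ref{sec:concluding} discusses larger
doubling.

\subsection{Notations}
Implicit constants may depend on $h,\sigma,\kappa,\delta,\ee$, and $o(1)$
tends to zero as $N\to\infty$, uniformly in $K$. We write $k\A$ for the
$k$-fold sumset and use the Pl\"unnecke--Ruzsa inequality
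$|j\A-k\A|\le K^{j+k}N$ (see \cite{TV}). For a nonzero rational $a$, we write
$|a|=\num(a)/\den(a)$ in lowest terms and put
$\hgt(a)=\max(\num(a),\den(a))$. The letter $p$ denotes a prime, and $v_p$ is
the $p$-adic valuation. The functions $\tau,\omega,\Omega$ count divisors,
distinct prime factors, and prime factors with multiplicity. Entropy $\HH$ and
mutual information $\II$ are taken with natural logarithms.

\section{Reduction to entropy estimates}\label{sec:reduction}

For any set $\A'\subseteq\A$ of nonzero numbers, the product of $h$
independent uniform elements of $\A'$ has entropy
$h\log|\A'|-\Delta_h(\A')$. Hence
\begin{equation}\label{eq:basic}
|\A^h|\ge|\A'|^he^{-\Delta_h(\A')}.
\end{equation}
Deleting $0$ from $\A$ at most doubles $K$. So in the lower bounds we may
assume that $0\notin\A$ and that $N=|\A|$ is large.

\begin{proof}[Proof of Theorems~\ref{thm:all} and \ref{thm:family} assuming
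Theorems~\ref{thm:crude} and \ref{thm:sharp}]
Since $e^{O(\ell^*)}=(K\log N)^{o(1)}$, Theorem~\ref{thm:family} follows from
\eqref{eq:sharp} and \eqref{eq:basic}. We have $\beta(\sigma)\to h\log h-h+1$
as $\sigma\to0$, so this gives Theorem~\ref{thm:all} when
$\log K\le(\log N)^{1/30}$. For larger $K$ we have $\ell\le2\log K$, and
Theorem~\ref{thm:crude} gives $|\A^h|\ge N^hK^{-O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile} assuming
Theorem~\ref{thm:family}]
For the lower bound, let $\sigma\to0$ if $\kappa=0$. If $\kappa>0$, choose
$\sigma$ with $h^\sigma=\lambda$. Then
$h\kappa/\sigma+\beta(\sigma)=\lambda h\log h-h+1$.

For the upper bound, put $\psi(s)=s\log s-s+1$ and
$x=\lfloor2N(\log N)^\kappa\rfloor$, and fix $\lambda'\in(1/h,\lambda)$. For
large $N$, at least $N$ positive integers $n\le x$ have
$\omega(n)\ge\lambda'\log\log x$. This follows from the Hardy--Ramanujan
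theorem if $\kappa=0$, and from the Sathe--Selberg theorem
\cite[Chapter II.6]{Ten} if $\kappa>0$. Let $\A$ consist of $N$ of them, so
that $|\A+\A|\le2x$.

Put $s=h\lambda'$, and let $\Omega^*$ count the prime factors exceeding $2s$,
with multiplicity. Every $n\in\A^h$ has $\Omega^*(n)\ge s\log\log x-O(1)$.
Also $\sum_{n\le x^h}s^{\Omega^*(n)}\ll x^h(\log x)^{s-1}$ by the standard
mean value bound \cite[Chapter III.3]{Ten}. Hence
$|\A^h|\ll N^h(\log N)^{h\kappa-\psi(s)}$. As $\lambda'\to\lambda$, we have
\[
\psi(s)-h\kappa\to\psi(h\lambda)-h\psi(\lambda)=\lambda h\log h-h+1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:crude}: predicting the prime factors}
\label{sec:predict}

There is no restriction on $K$ in this section. Let $X,U$ be independent and
uniform on $\A$, and put $S=X+U$. For every positive integer $n$,
\begin{equation}\label{eq:two}
\II(X;S)\le\log K,\qquad \PP(n\text{ divides }X)\le Ke^{-\HH(U\bmod n)}.
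\end{equation}
The first bound holds because $\II(X;S)=\HH(S)-\HH(U)$. For the second, choose
one element of $\A$ in each class modulo $n$ that meets $\A$. There are at
least $e^{\HH(U\bmod n)}$ of these, and their sums with the multiples of $n$
in $\A$ are distinct.

For a positive integer $m$ and a prime $p$, put
\[
\eta(m,p)=\HH(U\bmod mp\mid U\bmod m)\in[0,\log p].
\]
Call $(m,p)$ \emph{full} if $\eta(m,p)\ge\log p-1/3$. Since conditioning
reduces entropy,
\begin{equation}\label{eq:mono}
\eta(m',p)\ge\eta(m,p)\qquad\text{if }m'\mid m\text{ and }v_p(m')=v_p(m).
\end{equation}
If $|n|=p_1\cdots p_k$ with $p_1\le\dots\le p_k$, the \emph{steps} of $n$ are
the pairs $(p_1\cdots p_{j-1},p_j)$. The sum of $\eta$ over these steps is
$\HH(U\bmod n)$. Let $W(n)$ be the sum of $\min(\eta,1)$ over them.

The entropic Ruzsa distance between finitely supported random variables in an
abelian group is $d(R,R')=\HH(R-R')-\frac12\HH(R)-\frac12\HH(R')$, computed
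with independent copies. It is nonnegative and invariant under translating
either variable, and $|\HH(R)-\HH(R')|\le2d(R,R')$.

\begin{theorem}[Propositions 1.3 and 1.4 in \cite{GMT}]\label{thm:GMT}
There is an absolute constant $\ee_0>0$ such that the following hold.
\begin{enumerate}
\item If $d(R,R')\le\ee_0$, then $R$ and $R'$ are both within distance
$12d(R,R')$ of the uniform distribution on some finite subgroup.
\item For every homomorphism $\pi$,
\[
d(R,R')\ge d(\pi R,\pi R')+\sum_{a,b}\PP(\pi R=a)\,\PP(\pi R'=b)\,
d\big((R\mid\pi R=a),(R'\mid\pi R'=b)\big).
\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:nonfull}
For every nonzero integer $n$, the steps that are not full contribute
$O(\log K)$ to $W(n)$.
\end{lemma}

\begin{proof}
Put $\Phi(m)=d(U\bmod m,U\bmod m)$. Then $0\le\Phi(m)\le d(U,U)\le2\log K$.
Fix $(m,p)$ and let $\gamma=\Phi(mp)-\Phi(m)$. Let $U_a$ be $U\bmod mp$
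conditioned on $U\equiv a\pmod m$, translated so that it lies in the subgroup
of order $p$. By Theorem~\ref{thm:GMT}(2), there is $b$ with
$\E_ad(U_a,U_b)\le\gamma$, where $a$ has the law of $U\bmod m$. In particular
$|\eta(m,p)-\HH(U_b)|\le2\gamma$.

If $\gamma\le\ee_0$, then Theorem~\ref{thm:GMT}(1) shows that $\HH(U_b)$ is
within $24\gamma$ of $0$ or of $\log p$. So in all cases
$\min(\eta,1,\log p-\eta)\ll\gamma$. For a step that is not full, this gives
$\min(\eta,1)\ll\gamma$. The increments $\gamma$ over the steps of $n$ are
nonnegative and sum to at most $2\log K$.
\end{proof}

\begin{lemma}\label{lem:valuation}
Let $p\nmid m$. Condition on any event, determined by $X$, on which $m$
divides $X$. Under this conditioning,
\[
\HH(v_p(X)\mid S)\le1+\E\sum_{0\le e<v_p(X)}\min(\eta(mp^e,p),1).
\]
\end{lemma}

\begin{proof}
Reveal the indicators of $v_p(X)>e$ for $e=0,1,\dots$ in turn. On the event
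$v_p(X)\ge e$, the variable $U$ is still uniform on $\A$, and
$S\equiv U\pmod{mp^e}$. The next indicator is determined by $S$ and
$U\bmod mp^{e+1}$, so its entropy given $S$ is at most
$\min(\eta(mp^e,p),1)$. Apply the chain rule, and bound the term $e=v_p(X)$
by $1$.
\end{proof}

\begin{lemma}\label{lem:weight}
We have $\E W(X)\ll\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonfull}, it suffices to bound the expected number of full
steps of $X$.

First fix $p<20$. If $X$ has at least $j$ full steps at $p$, then by
\eqref{eq:mono} it is divisible by the least power $p^e$ with
$\HH(U\bmod p^e)\ge j/3$. By \eqref{eq:two} this has probability at most
$Ke^{-j/3}$. So these primes contribute $O(\ell)$.

Let $\cT$ be the set of primes $p>20$ at which $X$ has a full step. They are
all at most $2N$. Put $n=\prod_{p\in\cT}p^{v_p(X)}$, and let $j_p$ be the
number of full steps of $n$ at $p$. By \eqref{eq:mono}, for $p\in\cT$ this is
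at least the number of full steps of $X$ at $p$. By \eqref{eq:two},
\[
\HH(n)\ge\E\sum_{p\in\cT}j_p(\log p-\tfrac13)-\log K.
\]

In the other direction, $\HH(n)\le\log K+\HH(\cT)+\HH(n\mid S,\cT)$. Apply
Gibbs' inequality with the distribution on sets of primes up to $2N$ that is
proportional to $\prod_{p\in\cT}e^4/p$. This gives
\[
\HH(\cT)\le\E\sum_{p\in\cT}(\log p-4)+O(\log\log N).
\]
Given $\cT$, reveal the exponents of $n$ in increasing order of the primes.
Lemmas~\ref{lem:valuation} and \ref{lem:nonfull} give
\[
\HH(n\mid S,\cT)\le\E\big(|\cT|+W(n)\big)
\le\E\sum_{p\in\cT}(1+j_p)+O(\log K).
\]
Combining these bounds,
\[
\E\sum_{p\in\cT}\Big((j_p-1)\log p+3-\tfrac43j_p\Big)\ll\ell .
\]
Each summand is at least $j_p$, because $j_p\ge1$ and $\log p\ge3$.
\end{proof}

Write $X_{<p}$ for the list of exponents $v_q(X)$ with $q<p$.

\begin{proposition}\label{prop:predict}
There are functions $f_p$ such that
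$\sum_p\PP\big(v_p(X)\ne f_p(X_{<p})\big)\ll\ell$.
\end{proposition}

\begin{proof}
Take the primes in increasing order. For each $p$, test divisibility by
$p,p^2,\dots$ until a test fails. Define $f_p(X_{<p})$ by following the more
likely outcome of each test at $p$.

Consider one test, and condition on all earlier outcomes. Let $m$ be the
divisor of $X$ found so far, let $\chi$ be the indicator that $mp$ divides
$X$, and let $\theta=\E\chi$. It suffices to bound the expected sum of
$\min(\theta,1-\theta)$ over the tests performed. The successful tests are the
steps of $X$, so the tests with $\eta(m,p)>1/3$ contribute at most $3\E W(X)$.

Suppose that $\eta(m,p)\le1/3$. Since $S\equiv U\pmod m$, the variable $S$
determines the most likely value $\hat u$ of $U\bmod mp$ given $U\bmod m$.
By Jensen's inequality, $U\equiv\hat u\pmod{mp}$ with probability at least
$e^{-1/3}>2/3$, and this event is independent of $X$. So the event
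$S\equiv\hat u\pmod{mp}$ has probability at least $2/3$ if $\chi=1$, and at
most $1/3$ if $\chi=0$. By Pinsker's inequality,
\[
\II(\chi;S)\ge\tfrac29\theta(1-\theta)\ge\tfrac19\min(\theta,1-\theta).
\]
By the chain rule, these tests contribute at most $9\II(X;S)\le9\log K$.
\end{proof}

We say that $X$ has an \emph{error} at $p$ if $v_p(X)\ne f_p(X_{<p})$. For
independent copies $X_1,\dots,X_h$, let $\rho_p$ be the expected number of
errors at $p$ given $\bX_{<p}$. By Proposition~\ref{prop:predict} and
independence,
\begin{equation}\label{eq:rho}
\sum_p\E\rho_p\ll\ell,\qquad
\PP(\text{at least two errors at }p\mid\bX_{<p})\le\rho_p^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:crude}]
Let $(X_i,S_i)$ be independent copies of $(X,S)$. By \eqref{eq:two},
\[
\HH(\bX\mid\Pi)\le h\log K+\HH(\bX\mid\Pi,S_1,\dots,S_h).
\]
The signs of the $X_i$ have entropy $O(1)$. At each prime in turn, we reveal
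first which $X_i$ have errors, and then their exponents.

Given $\bX_{<p}$, the indicator that there are at least two errors has entropy
at most $2\rho_p$, since the binary entropy function at $x$ is at most
$2\sqrt x$. A single error changes the sum of the exponents, so this indicator
and $v_p(\Pi)$ determine whether there is any error. Hence the set of indices
with errors has conditional entropy at most $(2+h)\rho_p$. By
Lemma~\ref{lem:valuation}, the exponents at the errors have total conditional
entropy at most $\sum_p\E\rho_p+h\E W(X)$. The theorem follows from
\eqref{eq:rho} and Lemma~\ref{lem:weight}.
\end{proof}

\section{Divisibility and ratios of small height}\label{sec:div}

From now on we assume that $\ell\le(\log N)^{1/25}$. Put
\[
t=\lceil e^{\ell^4}\rceil,\quad Y=e^{\ell^{11}},\quad y=Y^2,\quad
D=\ell^{14},\quad z=N^{1/\ell^{10}},\quad Z=\lceil N^{1/\ell^7}\rceil .
\]
Then $t<Y<y<e^D<z<Z$. Both $K$ and $\log N$ are at most $e^\ell$.

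\begin{theorem}[Theorem 1.1 in \cite{San}]\label{thm:San}
The set $2\A-2\A$ contains a proper progression
$\{\sum_{j\le r}n_jg_j:|n_j|\le L_j\}$ with $r\ll\log^62K$ and size at least
$N\exp(-O(\log^72K))$.
\end{theorem}

Replace each $L_j$ by $\lfloor L_j/t\rfloor$, and call the resulting
progression $\Q$. This loses a factor of at most $(2t)^r$ in size, and the
longest side of $\Q$ has at least $|\Q|^{1/r}$ terms. Now divide both $\A$ and
$\Q$ by the greatest common divisor of $\Q$. This does not affect $\Delta_h$.
It only shifts the valuations, so Section~\ref{sec:predict} still applies.

Thus, \emph{in the rest of the proof}, $\A$ is a set of nonzero rationals,
$\Q$ is a symmetric set of integers that contains $0$ and generates $\Z$, and
for some positive integer $w$,
\begin{equation}\label{eq:Q}
t\Q\subseteq2\A-2\A,\qquad|\Q|\ge Ne^{-O(\ell^{10})},\qquad
\{jw:|j|\le Z\}\subseteq\Q .
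\end{equation}
Let $q_0=\max\Q$. The bound $|\A+t\Q|\le K^5N$ has two immediate consequences.
The set $\A$ meets at most $K^5N/|\Q|$ cosets of $\Z$, and the translates of
$\A\cap(-q_0/2,q_0/2)$ by $q_0,2q_0,\dots,tq_0$ are disjoint subsets of
$\A+t\Q$. Therefore
\begin{equation}\label{eq:den}
|\{\den(a):a\in\A\}|\le Y,\qquad|\{a\in\A:|a|<q_0/2\}|\le K^5N/t=o(N).
\end{equation}

Let $\A_m=\{a\in\A:m\mid\num(a)\}$. Call $m$ \emph{complete} if $t\Q$ meets
every class modulo $m$. Call an incomplete $m$ \emph{isolating} if
$|\Q\bmod m|>|\Q|/2$, and \emph{deficient} otherwise.

\begin{lemma}\label{lem:div}
For every $m$ we have $|\A_m|\le K^5N/|t\Q\bmod m|$. Moreover:
\begin{enumerate}
\item If $m$ is complete, then $m\le N^2$ and $|\A_m|\le K^5N/m$. Every
$m\le t$ is complete, and so is every $m\le Z$ coprime to $w$.
\item If $m$ is incomplete, then $|\A_m|\le K^5N/t$. If $m$ is isolating, then
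$|\A_m|\le e^{O(\ell^{10})}$.
\item For any nonnegative weights $c_m$,
\[
\sum_{m\textup{ deficient}}c_m|\A_m|\le\frac{4K^5N}{t}
\max_{1\le v\le2q_0}\sum_{m\mid v}c_m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Translates of $\A_m$ by integers that are distinct modulo $m$ are disjoint.
This gives the first assertion.

Suppose that $m$ is incomplete. Let $\bar\Q$ be the image of $\Q$ modulo $m$,
and let $G$ be the stabilizer of $t\bar\Q$, a proper subgroup. Since $\bar\Q$
contains $0$ and generates $\Z/m\Z$, we have $|\bar\Q+G|\ge2|G|$. Kneser's
theorem (see \cite{TV}) gives
\[
|t\bar\Q|\ge t|\bar\Q+G|-(t-1)|G|\ge t|\bar\Q|/2\ge t .
\]
Together with \eqref{eq:Q} and $|t\Q|\le K^4N\le N^2$, this proves (1) and
(2).

If $m$ is deficient, then by Cauchy--Schwarz at least
$|\Q|^2/|\bar\Q|-|\Q|\ge|\Q|^2/(2|\bar\Q|)$ ordered pairs of distinct elements
of $\Q$ are congruent modulo $m$. So $|\A_m|$ is at most $4K^5N/(t|\Q|^2)$
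times the number of such pairs. Multiplying by $c_m$ and summing gives (3).
\end{proof}

The next lemma is a relative of the bounds for sums of dilates in
\cite{Bukh,BS}.

\begin{lemma}\label{lem:dilate}
For every nonzero rational $\mu$,
\[
|\{a\in\A:\mu a\in\A\}|\le\frac{K^6N}{\min(\hgt(\mu),Z)}.
\]
\end{lemma}

\begin{proof}
The left side is the same for $\mu$ and $1/\mu$, so we may assume that
$\alpha:=\den(\mu)=\hgt(\mu)$. Let $G$ be the group of numbers $wx$, where $x$
is a rational with denominator coprime to $\alpha$. Put $G'=\mu^{-1}\cdot G$.
Since $\num(\mu)$ is coprime to $\alpha$, we have $G'=\alpha\cdot G$.

Suppose that $\A$ meets $k$ cosets of $G$, and let $\mathcal B$ be a largest
intersection of $\A$ with a coset of $G'$. The elements being counted lie in
at most $k$ cosets of $G'$, so there are at most $k|\mathcal B|$ of them. On
the other hand, $\A+\{w,2w,\dots,Zw\}$ meets at least $k\min(\alpha,Z)$ cosets
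of $G'$. Adding $\mathcal B$ gives
$k|\mathcal B|\min(\alpha,Z)\le|4\A-2\A|\le K^6N$.
\end{proof}

Let $\A'\subseteq\A$ with $|\A'|\ge\delta N$, and let $\bX$ have independent
coordinates uniform on $\A'$. Let $\bX'$ be any random $h$-tuple of elements
of $\A$, possibly dependent on $\bX$. Lemma~\ref{lem:dilate} gives
\begin{equation}\label{eq:coupling}
\PP(X_i'=\mu_iX_i\text{ for all }i)\ll
K^{6h}\prod_{i=1}^h\min(\hgt(\mu_i),Z)^{-1}.
\end{equation}
If $\mu_1\cdots\mu_h=1$, put $n=\prod_i\den(\mu_i)=\prod_i\num(\mu_i)$. Each
$n$ arises from at most $2^h\tau(n)^{2h}$ tuples $(\mu_i)$. We will use the
identity and the standard bound
\begin{equation}\label{eq:n}
\prod_i\hgt(\mu_i)=n\exp\Big(\frac12\sum_i\big|\log|\mu_i|\big|\Big),\qquad
\sum_{n\le x}\frac{\tau(n)^k}{n}\le(1+\log x)^{2^k}.
\end{equation}

\begin{proposition}\label{prop:small}
Let $\bX,\bX'$ be as above, with $X_1\cdots X_h=X_1'\cdots X_h'$. Suppose
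that, with probability at least $1-1/\log N$, we have $\hgt(X_i'/X_i)\le e^D$
for all $i$. Then $\HH(\bX\mid\bX')\ll\ell^*$.
\end{proposition}

\begin{proof}
Replace $\bX'$ by $\bX$ on the exceptional event. The new tuple has entropy
$O(1)$ given the old one, so we may assume that the height bound always holds.

Let $n$ be the integer attached to the ratios $X_i'/X_i$, and take
$k=\lfloor(\log\ell)/\log4\rfloor$. By \eqref{eq:coupling} and \eqref{eq:n},
\[
\E\tau(n)^k\ll K^{6h}(1+hD)^{2^{k+2h}}\le e^{O(\ell)}.
\]
Jensen's inequality gives
\begin{equation}\label{eq:tau}
\E\,\omega(n)\ll\E\log\tau(n)\ll\ell/\log\ell .
\end{equation}
So the two tuples differ at few primes. It remains to locate those primes.

Apply Proposition~\ref{prop:predict} to $\A'$. Let $\mathbf v_p$ and
$\mathbf v_p'$ be the vectors of exponents of $p$ in $\bX$ and $\bX'$. Let
$\mathbf f_p$ be the prediction for $\mathbf v_p$ made from $\bX_{<p}$. Note
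that $p\mid n$ exactly when $\mathbf v_p\ne\mathbf v_p'$. Put
$\gamma=(\log\ell)^{-2}$ and
\[
\pi_p=\begin{cases}\gamma&\text{if }\mathbf v_p'\ne\mathbf f_p,\\
\min(\gamma,\rho_p^2)&\text{if }\mathbf v_p'=\mathbf f_p.\end{cases}
\]
This is a function of $\bX'$ and $\bX_{<p}$. Apply Gibbs' inequality to
$v_p(n)$, with the distribution that gives mass $1-\pi_p$ to $0$ and mass
$\pi_p/(j(j+1))$ to each $j\ge1$. Given $\bX'$ and $v_p(n)=j$, there are at
most $(2j+1)^h$ choices for $\mathbf v_p$. Hence
\begin{equation}\label{eq:code}
\HH(\mathbf v_p\mid\bX',\bX_{<p})\le
\E\Big(2\pi_p+1_{p\mid n}\log\frac1{\pi_p}+O\big(\log(1+v_p(n))\big)\Big).
\end{equation}

If $\mathbf v_p'\ne\mathbf f_p$, then either $p\mid n$ or some $X_i$ has an
error at $p$. Thus
\[
\E\pi_p\le\gamma\,\E1_{p\mid n}+2\sqrt\gamma\,\E\rho_p .
\]
If $\mathbf v_p'=\mathbf f_p$ and $p\mid n$, then $\mathbf v_p$ and
$\mathbf f_p$ are different vectors with the same sum, so there are at least
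two errors at $p$. Writing $\log^+=\max(\log,0)$, we get
\[
1_{p\mid n}\log\frac1{\pi_p}\le1_{p\mid n}\log\frac1\gamma
+1_{\text{at least two errors at }p}\log^+\frac{\gamma}{\rho_p^2}.
\]
The last term depends only on $\bX$. By \eqref{eq:rho} and
$\log^+x\le\sqrt x$, its expectation is at most $\sqrt\gamma\,\E\rho_p$.

Sum \eqref{eq:code} over $p$, and add $O(1)$ for the signs. By \eqref{eq:rho}
and \eqref{eq:tau},
\[
\HH(\bX\mid\bX')\ll\frac{\ell}{\log\ell}\log\frac1\gamma+\sqrt\gamma\,\ell
\ll\ell^*.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}: reduction to the essential case}
\label{sec:large}

We keep the normalization \eqref{eq:Q}. The essential case is the following
statement, proved in Section~\ref{sec:essential}.

\begin{theorem}\label{thm:essential}
If at least $N/2$ elements of $\A$ have $\num(a)\le N^{16h}$, then
\eqref{eq:sharp} holds for some $\A'\subseteq\A$ with $|\A'|\ge N/3$.
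\end{theorem}

In the other case the defect is negligible.

\begin{proposition}\label{prop:large}
Fix $\delta>0$. If at least $\delta N$ elements of $\A$ have
$\num(a)>N^{16h}$, then there is $\A'\subseteq\A$ with $|\A'|\ge\delta N/2$
and $\Delta_h(\A')\ll\ell^*$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:inverse} and \ref{thm:sharp} assuming
Theorem~\ref{thm:essential} and Proposition~\ref{prop:large}]
Theorem~\ref{thm:sharp} follows on taking $\delta=1/2$. Under the hypotheses
of Theorem~\ref{thm:inverse}, Proposition~\ref{prop:large} and
\eqref{eq:basic} show that fewer than $\ee N/2$ elements have
$\num(a)>N^{16h}$. By \eqref{eq:den}, all but $o(N)$ elements have
$\den(a)\le\num(a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
\textbf{Step 1: Discard atypical elements.}
Let $k=\lceil10\ell\rceil$, and let $\Lambda_k\ge0$ be the generalized von
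Mangoldt function, defined by $\sum_{m\mid n}\Lambda_k(m)=(\log n)^k$. Summing
this identity over $n\le N^2$ gives
$\sum_{m\le N^2}\Lambda_k(m)/m\le2(2\log N)^k$. By Lemma~\ref{lem:div},
\[
\sum_{m\text{ complete}}\Lambda_k(m)|\A_m|\le2K^5N(2\log N)^k,\qquad
\sum_{m\text{ deficient}}\Lambda_k(m)|\A_m|\le\frac{4K^5N}t(\log2q_0)^k .
\]
Put $T(a)=\log\num(a)$. Let $\A'$ consist of the $a\in\A$ with
$\num(a)>N^{16h}$, $|a|\ge q_0/2$, and
\begin{equation}\label{eq:good}
\sum_{\substack{m\mid\num(a)\\ m\text{ not isolating}}}\Lambda_k(m)
\le\frac12\Big(\frac{T(a)}{2h}\Big)^k .
\end{equation}
The first two conditions give $T(a)\ge\max(16h\log N,\frac12\log2q_0)$. By
Markov's inequality, the number of elements that satisfy them but fail
\eqref{eq:good} is $\ll K^5N(4^{-k}+(4h)^k/t)=o(N)$. With \eqref{eq:den},
this gives $|\A'|\ge\delta N/2$.

\medskip\noindent
\textbf{Step 2: A large common factor almost determines an element.}
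Say that $a\in\A'$ is \emph{tied} to a positive integer $n$ if
\[
n\le\num(a)^{2h}\qquad\text{and}\qquad\gcd(n,\num(a))\ge\num(a)^{1/(2h)}.
\]
In that case $n>1$, and \eqref{eq:good} gives
\[
\sum_{\substack{m\mid n\\ m\text{ isolating}}}\Lambda_k(m)1_{a\in\A_m}
\ge\frac12\Big(\frac{T(a)}{2h}\Big)^k\ge\frac12\Big(\frac{\log n}{4h^2}\Big)^k .
\]
By Lemma~\ref{lem:div}(2), the sum of the left side over all $a$ is at most
$e^{O(\ell^{10})}(\log n)^k$. So at most $Y$ elements are tied to any given
$n$. Call an ordered pair of elements of $\A'$ \emph{linked} if one of them is
tied to the numerator of the other. There are at most $2NY$ linked pairs.

\medskip\noindent
\textbf{Step 3: Pair off the variables.}
Consider a solution of $a_1\cdots a_h=a_1'\cdots a_h'$ in $\A'$. We eliminate
its variables successively. At each stage we have an equation
$\prod_{i\in I}a_i=\mu\prod_{j\in J}a_j'$, where $\mu$ is determined by the
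eliminated variables. Let $a$ be a remaining variable with the largest
numerator. By symmetry, suppose that $a=a_{i_0}$ is on the left. Then
$\num(a)$ divides
\[
\num(\mu)\prod_{j\in J}\num(a_j')\prod_{i\in I\setminus\{i_0\}}\den(a_i).
\]
There are at most $2h$ factors. Each is at most $\num(a)^{2h}$, because
$\den\le\num$ on $\A'$. So $a$ is tied to one of them.

If $a$ is tied to $\num(\mu)$ or to a denominator, we eliminate $a$ alone. By
\eqref{eq:den}, it has at most $Y(Y+1)$ possible values once $\mu$ is known.
Otherwise we eliminate a linked pair $(a,a_j')$.

There are $O(1)$ possible patterns of elimination. So only
$O(N^{h-1}Y^{4h})$ solutions lead to fewer than $h$ pairs. In every other
solution, we can permute the $a_i'$ so that all the pairs $(a_i,a_i')$ are
linked. Any $h-1$ of these pairs determine the ratio of the remaining one. By
Lemma~\ref{lem:dilate}, the number of such solutions in which some ratio has
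height above $e^D$ is $\ll(NY)^{h-1}K^6Ne^{-D}$. Hence all but at most $N^h/Y$
solutions can be permuted so that $\hgt(a_i'/a_i)\le e^D$ for every $i$.

\medskip\noindent
\textbf{Step 4: Bound the defect.}
Let $\bX$ have independent coordinates uniform on $\A'$, and let $\bX^*$ be a
conditionally independent copy of $\bX$ given $\Pi$. Each solution is taken by
$(\bX,\bX^*)$ with probability at most $|\A'|^{-h}$. So a suitable random
permutation $\bX'$ of $\bX^*$ satisfies the hypothesis of
Proposition~\ref{prop:small}. Therefore
\[
\Delta_h(\A')=\HH(\bX\mid\bX^*)\le\log h!+\HH(\bX\mid\bX')\ll\ell^*.\qedhere
\]
\end{proof}

\section{Localized factorizations in a random model}\label{sec:model}

For a tuple $\bm=(m_1,\dots,m_h)$ of positive integers, let $R(\bm)$ be the
number of tuples $\bm'$ of positive integers with
\[
m_1'\cdots m_h'=m_1\cdots m_h,\qquad|\log(m_i'/m_i)|\le D\quad(1\le i\le h).
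\]

\begin{proposition}\label{prop:model}
Let $\cP$ consist of the primes in $(y,z]$, apart from a set whose reciprocals
sum to at most $1$. Form $\bm$ by treating the primes $p\in\cP$ independently.
Each $p$ is used with probability $h/p$, and is then put into one uniformly
chosen $m_i$. For fixed $\sigma>0$,
\[
\E R(\bm)^\sigma\le\ell^{O(1)}(\log N)^{\sigma\beta(\sigma)}.
\]
\end{proposition}

\begin{proof}
Put $M=m_1\cdots m_h$, $\lambda=h^\sigma$ and $P=R(\bm)h^{-\omega(M)}$, so
that $R(\bm)^\sigma=\lambda^{\omega(M)}P^\sigma$. For
$\theta\in[-1/D,1/D]^{h-1}$, with $\theta_h=0$, define
\[
\phi_p(\theta)=\frac1h\sum_{j=1}^hp^{i\theta_j},\qquad
\phi_M=\prod_{p\mid M}\phi_p,\qquad
G=\exp\Big(-h\sum_{p\in\cP}\frac{1-|\phi_p|^2}p\Big).
\]
Integrals without limits are over this box.

For real $x$ we have
$1_{|x|\le D}\le2D\int_{-1/D}^{1/D}(1-D|s|)e^{isx}\,ds$. Apply this to
$x=\log(m_j'/m_j)$ for $j<h$, and sum over all factorizations $\bm'$ of $M$.
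Given $M$, the tuple $\bm$ is a uniform factorization of $M$. We obtain
\[
P\le(2D)^{h-1}\int|\phi_M|,\qquad\E(P\mid M)\le(2D)^{h-1}\int|\phi_M|^2 .
\]
Put $B=(\log N)^{h(\lambda-1)}$. Since $\sum_{p\in\cP}1/p\le\log\log N$, we
have $\E\lambda^{\omega(M)}\le B$, and for $\gamma>0$,
\[
\E\lambda^{\omega(M)}|\phi_M|^\gamma
=\prod_{p\in\cP}\Big(1+\frac hp\big(\lambda|\phi_p|^\gamma-1\big)\Big)
\le B\exp\Big(-h\lambda\sum_{p\in\cP}\frac{1-|\phi_p|^\gamma}p\Big).
\]

We claim that
\begin{equation}\label{eq:moment}
\E\lambda^{\omega(M)}P^\sigma\le B\Big((2D)^{h-1}\int G\Big)^\sigma .
\end{equation}
If $\sigma\le1$, H\"older's inequality bounds the left side by
$B^{1-\sigma}(\E\lambda^{\omega(M)}P)^\sigma$. We then use the bound for
$\E(P\mid M)$, with $\gamma=2$ and $\lambda\ge1$.

If $\sigma\ge1$, we use the pointwise bound for $P$ and Minkowski's integral
inequality, with $\gamma=\sigma$. It remains to note that
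$\lambda(1-x^\sigma)/\sigma\ge1-x^2$ on $[0,1]$. For $\sigma\le2$ this holds
because $\lambda\ge2$ and $(1-x^\sigma)/\sigma$ decreases with $\sigma$. For
$\sigma\ge2$ it holds because $\lambda\ge\sigma$. This proves
\eqref{eq:moment}.

Next we estimate $\int G$. We have
\[
h(1-|\phi_p|^2)=\frac2h\sum_{j<k}\big(1-\cos((\theta_j-\theta_k)\log p)\big).
\]
For $0<|s|\le2/D$, apply Mertens' theorem and partial summation to the primes
in $(e^{2/|s|},z]$, all of which exceed $y$. This gives
\[
\sum_{p\in\cP}\frac{1-\cos(s\log p)}p\ge\log(1+|s|\log z)-O(1).
\]
Put $g_{jk}=(1+|\theta_j-\theta_k|\log z)^{-1}$. By the AM--GM inequality,
\[
G\ll\prod_{j<k}g_{jk}^{2/h}=\prod_j\Big(\prod_{k\ne j}g_{jk}\Big)^{1/h}
\le\frac1h\sum_j\prod_{k\ne j}g_{jk}.
\]
In the $j$th term we integrate in the variables $\theta_k-\theta_j$, and get
$\int G\ll(\log\log z/\log z)^{h-1}$. Since $\log z=\ell^{-10}\log N$, the
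proposition follows from \eqref{eq:moment}.
\end{proof}

\section{Proof of Theorem~\ref{thm:essential}: the essential case}
\label{sec:essential}

Let $\A^\circ$ be the set of $a\in\A$ with $\num(a)\le N^{16h}$ and
$|a|\ge q_0/2$. By \eqref{eq:den}, we have $|\A^\circ|\ge(1/2-o(1))N$. In
particular $w\le q_0\le2N^{16h}$, and all denominators in $\A^\circ$ are at
most $N^{16h}$.

Let $\cE$ be the set of primes $p>y$ that divide $w$ or one of these
denominators. By \eqref{eq:den}, we have $|\cE|\ll Y\log N$. Let $\cP$ be the
set of primes in $(y,z]$ outside $\cE$. Then Proposition~\ref{prop:model}
applies to $\cP$.

\begin{lemma}\label{lem:typical}
There is $\A'\subseteq\A^\circ$ with $|\A'|\ge N/3$ whose elements factor as
$a=s(a)m(a)b(a)$, where:
\begin{enumerate}
\item $s(a)$ is a rational involving only primes in $[2,y]\cup\cE$, and it
takes $e^{O(\ell^{13})}$ values;
\item $m(a)$ is a product of at most $20\ell$ distinct primes of $\cP$;
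\item $b(a)$ is a product of $O(\ell/\log\ell)$ primes, all exceeding $z$ and
outside $\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:div} to discard $o(N)$ elements several times.

First discard $\A_p$ for every prime $p\mid w$ with $p>e^{\ell^2}$. There are
$O(\log N)$ such primes, and each has $|\A_p|\le K^5Ne^{-\ell^2}$. Also
discard $\A_p$ for the remaining $p\in\cE$. For these,
$|\Q\bmod p|\ge\min(p,Z)\ge y$, so $|\A_p|\le K^5N/y$.

For large $v$, Rankin's trick shows that the sum of $1/m$ over the integers
$m>v^k$ with no prime factor above $v$ is $O(e^{-k}\log v)$. Each such $m$ has
a divisor in $(v^k,v^{k+1}]$. Take $k=\ell^2-1$. We apply this with
$v=e^{\ell^2}$, and then with $v=y$ and $m$ coprime to $w$. In both cases the
divisors are complete. So, with $o(N)$ exceptions, the part of $\num(a)$
composed of primes up to $y$ is at most $ty^{\ell^2}$. Together with
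\eqref{eq:den}, this gives (1).

At most $K^5N/y$ numerators are divisible by $p^2$ for some $p\in\cP$. If
$z^k\le Z$, the number of numerators with at least $k$ distinct prime factors
in $\cP$ is at most
\begin{equation}\label{eq:factorial}
K^5N(\log\log N)^k/k!.
\end{equation}
Taking $k=\lceil20\ell\rceil$ gives (2).

Finally, let $k=\lceil12\ell/\log\ell\rceil$. Suppose that $\num(a)$ has at
least $32hk$ prime factors above $z$, counted with multiplicity. The product
$m$ of the $k$ smallest is then at most $N^{1/2}\le|\Q|/2$, so it is not
isolating. The complete $m$ of this form account for at most
\[
K^5N\ell^{-k/2}\prod_{z<p\le N}\Big(1-\frac{\sqrt\ell}p\Big)^{-1}
\le K^5Ne^{-6\ell+O(\sqrt\ell\log\ell)}=o(N)
\]
elements. A positive integer $v\le2q_0$ has at most $\ell^{11}$ prime factors
above $z$, and hence $e^{O(\ell)}$ divisors of this form. By
Lemma~\ref{lem:div}(3), the deficient $m$ account for at most
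$Ne^{O(\ell)}/t=o(N)$ elements. This gives (3).
\end{proof}

The next lemma is the source of the exponent of $K$ in
Theorem~\ref{thm:family}.

\begin{lemma}\label{lem:transfer}
Let $X_1,\dots,X_h$ be independent and uniform on $\A'$, and put
$\bm=(m(X_i))_{i\le h}$. Then
\[
\E R(\bm)^\sigma\le K^h\ell^{O(1)}(\log N)^{\sigma\beta(\sigma)}.
\]
\end{lemma}

\begin{proof}
Let $S$ and $U$ be independent and uniform on $\A'+\A'$ and $\A'$
respectively, and put $V=S-U$. For $a\in\A'$ we have
$\PP(V=a)=1/|\A'+\A'|$. Hence
\begin{equation}\label{eq:dominate}
\PP(X_i=a)\le3K\,\PP(V=a).
\end{equation}
Let $m(V)$ be the product of the primes $p\in\cP$ with $V\equiv0\pmod p$. We
show that these primes occur almost independently.

Below, $q$ and $d$ are products of distinct primes of $\cP$, so $S$ and $U$
have well-defined residues modulo them. Let $\Sigma$ be $\A'$ or $\A'+\A'$. For
$\mathcal B\subseteq\Sigma$, let $\widehat{\mathcal B}(j/q)$ be the mean of
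$\exp(2\pi ij(x\bmod q)/q)$ over $x\in\mathcal B$.

Partition the rationals into progressions of length $Z$ and difference $w$. At
most $|\Sigma+\Q|/Z\le K^6N/Z$ of them meet $\Sigma$. Let $\mathcal B$ be one
of the nonempty intersections. As $w$ is coprime to every $q$, the large sieve
\cite[Chapter I.4]{Ten} gives
$\sum_{q\le\sqrt Z}\sum_j|\widehat{\mathcal B}(j/q)|^2\le2Z/|\mathcal B|$,
where $j$ runs over the reduced residues modulo $q$. Averaging with weights
$|\mathcal B|/|\Sigma|$ and using convexity,
\[
\sum_{q\le\sqrt Z}\sum_j|\widehat\Sigma(j/q)|^2\le6K^6 .
\]
Put $r_d=\PP(V\equiv0\bmod d)-1/d$. By Fourier inversion,
\[
r_d=\frac1d\sum_{q\mid d,\ q>1}\sum_j
\widehat{\A'+\A'}(j/q)\,\overline{\widehat{\A'}(j/q)}.
\]
Let $k=\lceil\ell^2\rceil$, so that $z^k\le\sqrt Z$. Every $q>1$ exceeds $y$.
By Cauchy--Schwarz,
\[
\sum_{\omega(d)\le k}|r_d|\le\frac{6K^6}y\prod_{p\in\cP}\Big(1+\frac1p\Big)
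\le\frac1Y .
\]

Let $F$ be a function on the products of distinct primes of $\cP$, with
$|F|\le1$. Write $F(n)=\sum_{d\mid n}g(d)$, so that $|g(d)|\le2^{\omega(d)}$.
Truncating this sum to $\omega(d)<k$ makes no error if $\omega(n)<k$.
Otherwise the error is at most
$1+\sum_{j<k}2^j\binom{\omega(n)}j\le3^k\binom{\omega(n)}k$. Therefore
$\E F(m(V))$ differs by at most
\[
3^k\big(Y^{-1}+2\ell^k/k!\big)\le e^{-\ell^2}
\]
from the mean of $F$ when each $p\in\cP$ occurs independently with probability
$1/p$.

Now take $h$ independent copies of $m(V)$. Their joint law is within total
variation distance $O(e^{-\ell^2})$ of the model in
Proposition~\ref{prop:model}, since forbidding a prime to occur twice costs
only $O(\sum_{p>y}p^{-2})$. By Lemma~\ref{lem:typical}(2), we have
$R(\bm)\le h^{20h\ell}$. Apply \eqref{eq:dominate} to the function
$\min(R,h^{20h\ell})^\sigma$, which is at most $e^{O(\ell)}$. The lemma
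follows from Proposition~\ref{prop:model}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:essential}]
Let $\bX$ and $\bm$ be as in Lemma~\ref{lem:transfer}, and put
$\bb=(b(X_i))_{i\le h}$. Then
\begin{equation}\label{eq:split}
\Delta_h(\A')=\HH(\bb\mid\Pi)+\HH(\bm\mid\Pi,\bb)+\HH(\bX\mid\Pi,\bb,\bm).
\end{equation}
The three factors in Lemma~\ref{lem:typical} involve disjoint sets of primes,
so $\Pi$ determines both $\prod_ib(X_i)$ and $\prod_im(X_i)$. An integer $n$
has at most $h^{\Omega(n)}$ ordered factorizations into $h$ positive factors.
So the first term in \eqref{eq:split} is $O(\ell/\log\ell)$.

For the third term, let $\bX'$ be a conditionally independent copy of $\bX$
given $(\Pi,\bb,\bm)$. The ratios $X_i'/X_i=s(X_i')/s(X_i)$ take
$e^{O(\ell^{13})}$ values. By \eqref{eq:coupling}, the probability that one of
them has height above $e^D$ is at most $e^{O(\ell^{13})-D}$. By
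Proposition~\ref{prop:small}, the third term is
$\HH(\bX\mid\bX')\ll\ell^*$.

For the second term, let $\bX'$ instead be a conditionally independent copy of
$\bX$ given $(\Pi,\bb)$. Define $\bm'$ from $\bX'$, and put $\nu_i=m_i'/m_i$.
Then $\prod_i\nu_i=1$ and $\hgt(\nu_i)\le\min(\hgt(X_i'/X_i),Z)$. Summing
\eqref{eq:coupling} over the values of $s(X_i')/s(X_i)$, we see that each
tuple $(\nu_i)$ has probability at most
$e^{O(\ell^{13})}/\prod_i\hgt(\nu_i)$. By \eqref{eq:n},
\[
\PP\big(\max_i|\log\nu_i|>D\big)\le
e^{O(\ell^{13})-D/2}\sum_{n\le Z^h}\frac{\tau(n)^{2h}}n\le\frac1{\log N}.
\]
Outside this event, $\bm'$ is one of $R(\bm)$ tuples determined by $\bX$. In
any case it is one of at most $N^h$ tuples. So
\[
\HH(\bm\mid\Pi,\bb)=\HH(\bm'\mid\bX)\le\E\log R(\bm)+O(1).
\]
By Jensen's inequality and Lemma~\ref{lem:transfer}, this is at most
\[
\frac h\sigma\log K+\beta(\sigma)\log\log N+O(\log\ell).
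\]
Inserting the three bounds in \eqref{eq:split} gives \eqref{eq:sharp}.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

When $K$ is well beyond the polylogarithmic range, the proof gives an explicit
loss that is smaller than any power of $K$.

\begin{theorem}\label{thm:explicit}
Fix $h\ge2$. Let $\A$ be a set of $N$ integers with $|\A+\A|\le KN$, where $N$
is large and $(\log\log N)^2\le\log K\le(\log N)^{1/30}$. Then
\[
|\A^h|\ge N^h\exp\Big(-O\Big(\frac{\log K\,\log\log\log K}{\log\log K}\Big)\Big).
\]
\end{theorem}

\begin{proof}
Here $\ell\asymp\log K$ and $\log\log N\le\sqrt\ell$. So \eqref{eq:factorial}
is $o(N)$ already for $k=\lceil20\ell/\log\ell\rceil$, and we may assume that
$\omega(m(a))\ll\ell/\log\ell$ in Lemma~\ref{lem:typical}. The second term in
\eqref{eq:split} is then bounded in the same way as the first. Thus
$\Delta_h(\A')\ll\ell^*$ in the essential case.
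Proposition~\ref{prop:large} covers the other case, and \eqref{eq:basic}
completes the proof.
\end{proof}

The exponent $1/30$ has not been optimized. However, our argument needs a
progression in $2\A-2\A$ whose length exceeds a large power of $K$, so it does
not give a small exponent of $K$ when $K$ is a power of $|\A|$. We expect that
the restriction is only an artifact of the method.

\begin{conjecture}
For every fixed $\ee>0$, Theorem~\ref{thm:family} holds in the range
$K\le|\A|^{1-\ee}$.
\end{conjecture}

This would imply the sum-product conjecture for the integers. Its analogue for
real numbers is false, by the work of Bloom, Sawin, Schildkraut and Zhelezov
\cite{BSSZ}. We do not know whether Theorem~\ref{thm:profile} holds over the
reals for every $\kappa$.

\begin{thebibliography}{99}

\bibitem{BS} A.~Balog and G.~Shakan, \emph{On the sum of dilations of a set},
Acta Arith. \textbf{164} (2014), 153--162.

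\bibitem{BSSZ} T.~F. Bloom, W.~Sawin, C.~Schildkraut, and D.~Zhelezov,
\emph{The sum-product conjecture is false for real numbers},
arXiv:2605.28781 (2026).

\bibitem{BC} J.~Bourgain and M.-C. Chang, \emph{On the size of $k$-fold sum
and product sets of integers}, J. Amer. Math. Soc. \textbf{17} (2004),
473--497.

\bibitem{Bukh} B.~Bukh, \emph{Sums of dilates}, Combin. Probab. Comput.
\textbf{17} (2008), 627--639.

\bibitem{ChangES} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum
set and product set}, Ann. of Math. (2) \textbf{157} (2003), 939--957.

\bibitem{ChangGAP} M.-C. Chang, \emph{Factorization in generalized arithmetic
progressions and applications to the Erd\H{o}s--Szemer\'edi sum-product
problems}, Geom. Funct. Anal. \textbf{13} (2003), 720--736.

\bibitem{ER} Gy.~Elekes and I.~Z. Ruzsa, \emph{Few sums, many products},
Studia Sci. Math. Hungar. \textbf{40} (2003), 301--308.

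\bibitem{Erd60} P.~Erd\H{o}s, \emph{An asymptotic inequality in the theory of
numbers}, Vestnik Leningrad. Univ. \textbf{15} (1960), no.~13, 41--49.

\bibitem{ES} P.~Erd\H{o}s and E.~Szemer\'edi, \emph{On sums and products of
integers}, Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

\bibitem{Ford} K.~Ford, \emph{The distribution of integers with a divisor in a
given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{Gal} P.~X. Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18}
(1971), 77--81.

\bibitem{GMT} B.~Green, F.~Manners, and T.~Tao, \emph{Sumsets and entropy
revisited}, arXiv:2306.13403 (2023).

\bibitem{HT} R.~R. Hall and G.~Tenenbaum, \emph{Divisors}, Cambridge
University Press, 1988.

\bibitem{NT} M.~B. Nathanson and G.~Tenenbaum, \emph{Inverse theorems and the
number of sums and products}, Ast\'erisque \textbf{258} (1999), 195--204.

\bibitem{PZ} D.~P\'alv\"olgyi and D.~Zhelezov, \emph{Query complexity and the
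polynomial Freiman--Ruzsa conjecture}, Adv. Math. \textbf{392} (2021), 108043.

\bibitem{PS} C.~Pomerance and A.~S\'ark\"ozy, \emph{On products of sequences
of integers}, Number Theory, Vol.~I (Budapest, 1987), North-Holland, 1990,
447--463.

\bibitem{San} T.~Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE
\textbf{5} (2012), 627--655.

\bibitem{Sol} J.~Solymosi, \emph{Bounding multiplicative energy by the
sumset}, Adv. Math. \textbf{222} (2009), 402--408.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge
University Press, 2006.

\bibitem{Ten} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic
number theory}, third ed., American Mathematical Society, 2015.

\bibitem{XZ} M.~W. Xu and Y.~Zhou, \emph{On product sets of arithmetic
progressions}, Discrete Anal. (2023), Paper No.~10.

\bibitem{ZZW} K.~Zhang, Y.~Zeng, and Y.~Wang, \emph{Near-quadratic sum-product
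estimates in fixed number fields}, arXiv:2610.36930 (2026).

\end{thebibliography}
\end{document}
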